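# Calibrated mean-field inference in high dimensions: dimension-free error bounds for expectation propagation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In fixed dimension, Han and Yang showed that mean-field variational Bayes gives an efficient point estimate and, with a bootstrap, valid uncertainty quantification. We obtain accurate point estimates and calibrated uncertainty when the dimension is proportional to the sample size. We use the adaptive TAP mean-field equations, also known as expectation propagation (EP).

For well-conditioned log-concave generalized linear models with an arbitrary design, we bound the total squared error in the posterior mean, the full covariance matrix and the marginals by a sum of fourth powers of the correlations that EP itself outputs. The constant does not depend on the dimension or the sample size, and the fourth power is sharp. For broad classes of random designs the sum is $O(1)$. We also prove that EP has at most one fixed point for log-concave sites, as conjectured by Dehaene and Barthelmé, and give an iteration that finds it at a dimension-free rate.

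## 1. Setting and results

Han and Yang [1] asked whether a mean-field approximation can support statistical inference. They answered yes in fixed dimension $d$. When $d$ is proportional to the sample size $n$, naive mean field can miss both the posterior mean and its uncertainty [10, 11].

Their weighted bootstrap can fail too. Take linear regression with an orthogonal design, unit noise and prior $\mathcal N(0,I)$. Its draws of $x_i^\top\theta$ are $W_iy_i/(1+W_i)$ with $W_i\ge0$. They always lie between $0$ and $y_i$, although the posterior is $\mathcal N(y_i/2,1/2)$.

Opper and Winther [2] proposed a corrected mean-field theory intended for general designs. Its equations are the fixed-point equations of Minka's EP [3]. This paper proves that they are accurate.

### The model

Let $X$ be an $N\times d$ matrix with nonzero rows $x_i^\top$, put $z_i=x_i^\top\theta$, and let
$$
\pi(d\theta)=\frac1Z\exp\Big(-\tfrac12\theta^\top A\theta+b^\top\theta-\sum_{i=1}^N\varphi_i(z_i)\Big)d\theta .
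$$
The indices $i$ are called *sites*. Our assumption is:

**(H)** $A\succ0$, each $\varphi_i$ is convex with 1-Lipschitz derivative, and $X^\top X\preceq\kappa A$.

The number $\kappa$ need not be small. Potentials with $l_i\le\varphi_i''\le L_i$ are put in this form by moving $l_iz_i^2/2$ into the Gaussian part and rescaling $x_i$. Examples include logistic, probit and Huber regression and Gaussian process classification. Product priors with curvature bounded above and below enter as coordinate sites.

We allow *probes*, which are sites with $\varphi_i\equiv0$. They leave $\pi$ unchanged and mark linear functionals of interest. The other sites are *active*.

### The approximation

We identify vectors with diagonal matrices when convenient. For $\tau,\nu\in\mathbb R^N$ define $q=\mathcal N(m,\Sigma)$ by
$$
\Sigma^{-1}=A+X^\top\tau X,\qquad \Sigma^{-1}m=b+X^\top\nu .\tag{1}
$$
Put
$$
G=X\Sigma X^\top,\quad m_i=x_i^\top m,\quad v_i=\sigma_i^2=G_{ii},\quad R_{ij}=\frac{G_{ij}}{\sigma_i\sigma_j},\quad \mathcal N_i=\mathcal N(m_i,v_i).
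$$
The *tilted marginals* are
$$
q_i\propto e^{-f_i}\mathcal N_i,\qquad f_i(z)=\varphi_i(z)-\tfrac12\tau_iz^2+\nu_iz .
$$
We call $(\tau,\nu)$ a *fixed point* if $\Sigma\succ0$, $\tau_iv_i<1$ (the cavity distributions are proper), and every $q_i$ has mean $m_i$ and variance $v_i$. At a probe this forces $\tau_i=\nu_i=0$. The EP approximation to $\log Z$ is
$$
\Phi=\log\int e^{-\theta^\top\Sigma^{-1}\theta/2+m^\top\Sigma^{-1}\theta}d\theta+\sum_i\log\mathbb E_{\mathcal N_i}e^{-f_i}.
$$

For computation, change variables so that $A=I$ and define
$$
U_i(m,v)=\inf_\rho\big\{\mathbb E_\rho\varphi_i+\mathrm{KL}(\rho\,\|\,\mathcal N(m,v))\big\},
$$
where $\rho$ ranges over laws on $\mathbb R$ with mean $m$, variance $v$ and finite fourth moment. The free energy is
$$
\mathcal F(m,\Sigma)=\tfrac12(|m|^2+\operatorname{tr}\Sigma-\log\det\Sigma)-b^\top m+\sum_iU_i(m_i,v_i).
$$

### Results

Throughout, $C$ and $c$ are positive constants depending only on $\kappa$. Matrix norms without a subscript are operator norms.

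**Theorem 1 (uniqueness and computation).**

(a) Let $A\succeq0$, and let each $\varphi_i:\mathbb R\to(-\infty,\infty]$ be convex, lower semicontinuous and finite on some open interval. Then there is at most one fixed point.

(b) Under (H) a fixed point exists, and it is the global minimizer of $\mathcal F$. For a step size $\eta=\eta(\kappa)$, the iteration
$$
m\leftarrow m-\eta\nabla_m\mathcal F,\qquad\Sigma^{-1}\leftarrow\Sigma^{-1}+2\eta\nabla_\Sigma\mathcal F
$$
started at $(0,I)$ converges to it. Each step multiplies $\mathcal F-\min\mathcal F$ by at most $1-c$.

Let $\mathcal P$ be the set of ordered pairs $i\ne j$ that are not both probes. At the fixed point define
$$
\boxed{\ \Delta=\sum_{(i,j)\in\mathcal P}v_iv_jR_{ij}^4\ }
$$
This quantity is computed from the EP output. To record any additional smoothness, put
$$
\vartheta=\min\Big\{1,\ \max_i\operatorname{Lip}(\varphi_i'')\,(x_i^\top A^{-1}x_i)^{1/2}\Big\},
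$$
with $\vartheta=1$ if some $\varphi_i''$ is not Lipschitz.

**Theorem 2 (main theorem).** Assume (H). Let $\mu$ and $\Gamma$ be the mean and covariance of $\pi$, and let $\pi_i$ be the law of $z_i$ under $\pi$. Then:

(a) $\ |\Sigma^{-1/2}(\mu-m)|^2+\|\Sigma^{-1/2}\Gamma\Sigma^{-1/2}-I\|_F^2\le C\vartheta^4\Delta$.

(b) $\ \sum_iv_i\,\mathrm{TV}(\pi_i,q_i)^2\le C\vartheta^2\Delta$.

(c) $\ |\log Z-\Phi|\le C\vartheta^2\sqrt{d\Delta}$.

(d) For every $w\ne0$, the laws of $w^\top\theta$ under $\pi$ and $q$ are within $C\vartheta\sqrt{1+\Delta}$ in total variation.

The order $\Delta$ in (a) is attained (Section 6). If $e^{-\varphi_i}$ arises by integrating out a local latent variable whose conditional law depends on $\theta$ only through $z_i$, then (b) also bounds the error in that variable's posterior.

**Theorem 3 (random designs).** Let $N\le\kappa n$, and let all $\varphi_i$ be as in (H).

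(a) Suppose that the pairs $(x_j,\varphi_j)$, $j\le n$, are independent, and that the other sites are deterministic probes. Let $b=0$ and $A=A_0+\lambda_0\sum_{j\le n}x_jx_j^\top$, with $A_0\succeq0$ and $\lambda_0\in[0,\kappa]$ deterministic. Assume
$$
\mathbb E|x_j^\top w|^6\le\kappa n^{-3}|w|^6\ \text{ for all }w,\qquad\mathbb E|\varphi_j'(0)|^6\le\kappa .
$$
Let $\mathcal E$ be the event that $\|X\|^2\le\kappa$, that $\max_i|x_i|\le\kappa\min_i|x_i|$, and that $A-\lambda_0x_jx_j^\top\succeq I$ for all $j\le n$. Then $\mathbb E[\Delta1_{\mathcal E}]\le C$.

(b) Let $A=I$, and let $X$ consist of a random $n\times d$ block $X_1$ above a deterministic diagonal $d\times d$ block. Suppose that the law of $X_1$ is invariant under sign changes of rows and columns, and that
$$
\mathbb P\big(|g(X_1)-\mathbb Eg(X_1)|>t\big)\le2e^{-nt^2/\kappa}
$$
for every $g$ that is 1-Lipschitz in Frobenius norm. Then, with probability at least $1-e^{-n}$, the following holds: if $\|X\|^2\le\kappa$ and $\min_i|x_i|\ge1/\kappa$, then $\Delta\le C$ simultaneously for all $b$ and all potentials.

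Part (a) allows correlated or discrete covariates and misspecified responses. Part (b) allows non-Gaussian product priors and adversarial responses, for example with a Gaussian design. On the stated events, Theorems 2 and 3 give the following.

* **When $d\asymp n$**, include the coordinates as sites. The squared errors in all $d$ means, all $d^2$ covariances and all $d$ marginals *sum* to $O_P(1)$. In particular, all but $O_P(\epsilon^{-2})$ of the $d$ EP credible intervals have posterior probability within $\epsilon$ of their nominal level.
* **When $d=o(n)$**, in the setting of Theorem 3(a) with bounded third derivatives, $\vartheta^2=O(d/n)$. The standardized mean and covariance errors are $O_P(d/n)$. The posterior of every linear functional is correct to $O_P(\sqrt{d/n})$ in total variation.

### Previous results

*Growing dimension.* Bounds for Gaussian variational inference are expressed in powers of $d/\sqrt n$ [7]. Higher-order Laplace expansions approach the threshold $d=o(n)$ [8]. Naive mean field is accurate under weak-interaction conditions on the design [9], which exclude the usual proportional regime.

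*Proportional regime.* The strongest results I know are these.

* Celentano, Fan, Lin and Mei [11] obtain total squared error $o(n)$ for a TAP approximation in correctly specified linear models with i.i.d. Gaussian design.
* Li, Fan, Sen and Wu [12] treat rotationally invariant linear models at high temperature.
* Sáenz and Sur [13] identify limiting marginals in generalized linear models with i.i.d. Gaussian design and strongly log-concave priors.
* Liu and Yu [14] obtain $O_P(1)$ errors for the mean and log evidence in the linear model with spherical prior and Marchenko–Pastur spectrum. They list other spectra, other priors and nonquadratic likelihoods as open directions.

*EP.* Dehaene and Barthelmé [4, 5] prove accuracy in fixed dimension. They conjecture uniqueness for log-concave sites [4, §1.4], and their one-dimensional setting is contained in Theorem 1(a). Opper, Paquet and Winther [6] derive perturbative corrections in powers of the correlations. Double-loop algorithms were known to reach a stationary point [15].

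To my knowledge, Theorem 2 is the first error bound for EP that is valid for every design and informative when $d\asymp n$.

*Limits.* The constant $C(\kappa)$ is not optimized and may be large. Our results do not subsume [11, 12, 14], which allow non-log-concave priors. Theorem 1 concerns sites depending on one linear functional each, and does not assert convergence of Minka's original iteration.

*Method.* We run Eldan's stochastic localization [16], using the EP mean as drift and the EP precision as control. Driving localization by a TAP mean comes from [17]; see also [18]. With our control, $\Delta$ satisfies a closed differential inequality, so only its initial value enters the bound. Theorem 1 uses the $L^2$ method of Cordero-Erausquelin, Fradelizi and Maurey [19].

## 2. Linearizing the equations

We use the following facts about a smooth probability density $e^{-V}$.

* **(F1)** If $\nabla^2V\succeq\lambda I$ with $\lambda>0$, the Poincaré, log-Sobolev and Talagrand inequalities hold with constant $1/\lambda$ [21]. If $0\prec M_1\preceq\nabla^2V\preceq M_2$, the covariance lies between $M_2^{-1}$ and $M_1^{-1}$ (Cramér–Rao and Brascamp–Lieb).
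* **(F2)** Let $Lu=\operatorname{tr}\nabla^2u-\nabla V\cdot\nabla u$. For $u\in C_c^\infty$,
$$\mathbb E(Lu)^2=\mathbb E\|\nabla^2u\|_F^2+\mathbb E\,\nabla u^\top\nabla^2V\nabla u,$$
and these functions $Lu$ are dense in the centered part of $L^2$ [19].
* **(F3)** If $\nabla^2V\succeq\lambda I$, the Poincaré constant is at most $(\|\mathrm{Cov}\|/\lambda)^{1/2}$ [20].
* **(F4)** A log-concave law on $\mathbb R$ with mean 0 and variance 1 has density at most 1, and each of its moments is universally bounded.

Write $\psi(\xi)=\big(\xi,(\xi^2-1)/\sqrt2\big)$.

**Lemma 4.** Let $\rho$ be $\lambda$-strongly log-concave on $\mathbb R$, with $\lambda>0$, mean 0 and variance 1. Put $F=\mathrm{Cov}_\rho(\psi)$. Then $\lambda\le1$ and $F^{-1}\succeq\lambda I$, strictly if $\lambda<1$.

*Proof.* Suppose first that $\rho$ is smooth. By (F1), $\lambda\le1$. By (F2) and (F3),
$$
\mathbb E(Lu)^2\ge\lambda(\mathbb Eu')^2+(\lambda+\sqrt\lambda)\operatorname{Var}u'.
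$$
For $g=k\cdot\psi$ we have $g'=k_1+\sqrt2k_2\xi$. Hence
$$
\operatorname{Var}g=\sup_u\big\{2\mathbb Eg'u'-\mathbb E(Lu)^2\big\}\le\frac{k_1^2}\lambda+\frac{2k_2^2}{\lambda+\sqrt\lambda}.
$$
Thus $F^{-1}\succeq\operatorname{diag}(\lambda,(\lambda+\sqrt\lambda)/2)$. Both inequalities extend to nonsmooth $\rho$ by Gaussian convolution and rescaling.

If $\lambda<1$, a null vector of $F^{-1}-\lambda I$ must be a multiple of $(1,0)$. But $(F^{-1})_{11}\ge1/F_{11}=1$. ∎

At a fixed point put
$$
\zeta=\Sigma^{-1/2}(\theta-m),\quad u_i=\Sigma^{1/2}x_i/\sigma_i,\quad\xi_i=u_i^\top\zeta,\quad F_i=\mathrm{Cov}_{q_i}(\psi(\xi_i)).
$$
Then $u_i^\top u_j=R_{ij}$. Write a quadratic polynomial modulo constants as
$$
r=(\ell,B)=\ell^\top\zeta+\zeta^\top B\zeta/\sqrt2,\qquad|r|^2=\operatorname{Var}_qr=|\ell|^2+\|B\|_F^2,
$$
with $B$ symmetric. Define $P_ir=(u_i^\top\ell,u_i^\top Bu_i)$. Its adjoint is $P_i^*s=s\cdot\psi(\xi_i)$.

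Now vary $(A,b,\tau,\nu)$ to first order, keeping these coordinates frozen. Modulo constants, set
$$
p=\dot b^\top\theta-\tfrac12\theta^\top\dot A\theta,\qquad s_i\cdot\psi(\xi_i)=\dot\nu_iz_i-\tfrac12\dot\tau_iz_i^2.
$$
Then $\log q$ changes by $r=(\ell,B)=p+\sum_iP_i^*s_i$, and
$$
\dot m=\Sigma^{1/2}\ell,\qquad\dot\Sigma=\sqrt2\,\Sigma^{1/2}B\Sigma^{1/2}.
$$
So $\mathbb E_q\psi(\xi_i)$ changes by $P_ir$, and $\log q_i$ changes by $c_i\cdot\psi(\xi_i)$, where $c_i=P_ir-s_i$. The linearized moment equations are $F_ic_i=P_ir$. Equivalently,
$$
s_i=(I-F_i^{-1})P_ir,\qquad Jr=p,\qquad J:=I+\sum_iP_i^*(F_i^{-1}-I)P_i.\tag{2}
$$

**Lemma 5.** In the setting of Theorem 1(a), $J\succ0$ at every fixed point. Hence the moment equations have invertible Jacobian in $(\tau,\nu)$. Under (H), $\tau_i\in[0,1]$ and $J\succeq(1+\kappa)^{-1}I$.

*Proof.* Put $h_i=\tau_iv_i$. Under $q_i$, the variable $\xi_i$ is $(1-h_i)$-strongly log-concave, so $h_i\ge0$. With $\hat A=\Sigma^{1/2}A\Sigma^{1/2}$ we have $\sum_ih_iu_iu_i^\top=I-\hat A$. Lemma 4 and $(u_i^\top Bu_i)^2\le|Bu_i|^2$ give
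$$
\langle r,Jr\rangle\ge|r|^2-\sum_ih_i|P_ir|^2\ge\ell^\top\hat A\ell+\operatorname{tr}(B\hat AB)\ge0.
$$
If $\langle r,Jr\rangle=0$, strictness in Lemma 4 forces $P_ir=0$ whenever $h_i>0$. The second expression then equals $|r|^2$, so $r=0$.

Under (H), integration by parts and moment matching give
$$
\mathbb E_{q_i}f_i'=\mathbb E_{q_i}[\xi_if_i']=0.\tag{3}
$$
Thus $\tau_i=\mathrm{Cov}_{q_i}(\varphi_i',z_i)/v_i\in[0,1]$, and $\hat A\succeq(1+\kappa)^{-1}I$. ∎

## 3. Proof of Theorem 1

We first prove (b), with $A=I$. In Steps 1–3 we consider one site and drop its index.

**Step 1: $U$ is convex in $(m,\log v)$.** Let $M=(m,v+m^2)$. Up to a constant, $U=\Psi(M)+\frac12\log v$, where
$$
\Psi(M)=\inf_\rho\Big\{\int\rho\log\rho+\mathbb E_\rho\varphi\Big\}
$$
is convex in $M$. Replacing $\varphi$ by $\varphi+\epsilon z^4$ gives functions $U_\epsilon\downarrow U$.

The exponential family proportional to $\exp(-\varphi-\epsilon z^4+k_1z+k_2z^2)$, $k\in\mathbb R^2$, is regular. It therefore attains every $(m,v)$ with $v>0$. The function $\Psi_\epsilon$ is the Legendre transform of its log-partition function. Its gradient is $k$, and its Hessian is the inverse covariance of $(z,z^2)$.

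Move $(m,\log v)$ linearly. Put $r=(\dot m/\sigma,\dot v/(\sqrt2v))$ and $\lambda=-2k_2v$. Then $\ddot M=(0,2v|r|^2)$, so
$$
\ddot U_\epsilon=r^\top F^{-1}r-\lambda|r|^2\ge0.
$$
This is Lemma 4 if $\lambda>0$, and is trivial otherwise. Let $\epsilon\downarrow0$.

**Step 2: regularity.** We can write
$$U=\inf_\xi\{\mathbb E\varphi(m+\sigma\xi)+\mathrm{KL}(\xi\,\|\,\mathcal N(0,1))\},$$
where $\xi$ is standardized. Each function in this infimum has Hessian at most $I$ in $(m,\sigma)$, and $\sigma$-derivative in $[0,\sigma]$. So $U$ is semiconcave. Together with Step 1, this makes $U$ continuously differentiable, with $2\partial_vU\in[0,1]$ and
$$
U(m',v')\le U(m,v)+\partial_mU\,(m'-m)+\partial_vU\,(v'-v)+\tfrac12(m'-m)^2+\tfrac12(\sigma'-\sigma)^2.\tag{4}
$$

**Step 3: fixed points are the critical points of $\mathcal F$.** For $k_2<0$, let $\rho_k\propto e^{-\varphi+k_1z+k_2z^2}$. Up to a constant, $\Psi(M)-k\cdot M$ is the infimum of $\mathrm{KL}(\rho\|\rho_k)$ over $\rho$ with moments $M$. Since $\rho_k$ is sub-Gaussian, this infimum vanishes exactly at the moments of $\rho_k$. So $\nabla\Psi(M)=k$ if and only if $\rho_k$ has moments $M$.

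Take $k=(m/v-\nu,(\tau-1/v)/2)$. When $\tau v<1$, moment matching is therefore equivalent to
$$\partial_vU=\tau/2,\qquad\partial_mU=\tau m-\nu.$$
With $\tau,\nu$ defined by these formulas, $\nabla\mathcal F=0$ is exactly (1). Moreover, (1) with $A=I$ and $\tau\ge0$ implies $\tau_iv_i<1$. This proves the claim. All critical points have $\Sigma$ in
$$\mathcal K=\{(1+\kappa)^{-1}I\preceq\Sigma\preceq I\}.$$

**Step 4: convexity and descent.** Join $w=(m,\Sigma)$ to $w'=(m',\Sigma')$ by moving $m$ linearly and setting $\Sigma_t=\Sigma^{1/2}e^{tH}\Sigma^{1/2}$. Along this path $\log\det\Sigma_t$ is linear. Each $\log v_i$ is convex, being the logarithm of a sum of exponentials. By Steps 1 and 2, each $U_i$ is convex along the path. Hence so is $\mathcal F$, and critical points are global minimizers.

If $\Sigma,\Sigma'\in\mathcal K$, the term $\frac12(|m|^2+\operatorname{tr}\Sigma)$ has second derivative at least $|m'-m|^2+c\|H\|_F^2$. Also $\|H\|_F$ is comparable to $\|\Sigma'-\Sigma\|_F$. In Euclidean norms this gives
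$$
\mathcal F(w')\ge\mathcal F(w)-C|\nabla\mathcal F(w)||w'-w|+c|w'-w|^2.
$$
So there is at most one critical point, and $\mathcal F(w)-\inf_{\mathbb R^d\times\mathcal K}\mathcal F\le C|\nabla\mathcal F(w)|^2$.

On $\mathcal K$ we also have $\sum_i(\sigma_i'-\sigma_i)^2\le C\|\Sigma'-\Sigma\|_F^2$. By (4),
$$
\mathcal F(w')\le\mathcal F(w)+\langle\nabla\mathcal F(w),w'-w\rangle+C|w'-w|^2.
$$
The update is $\Sigma_+^{-1}=(1-\eta)\Sigma^{-1}+\eta(I+X^\top\tau X)$, with $\tau_i=2\partial_vU_i$. It preserves $\mathcal K$ and satisfies $\Sigma_+-\Sigma=-2\eta\Sigma_+(\nabla_\Sigma\mathcal F)\Sigma$.

For small $\eta(\kappa)$, each step therefore decreases $\mathcal F$ by at least $c\eta|\nabla\mathcal F|^2$. The gap, the gradients and the step lengths all decay geometrically, so the iterates converge to a critical point. This proves (b).

**Step 5: general convex sites.** Suppose that there are two fixed points in (a). Replace $A$ by $A+\epsilon I$, and each $\varphi_i$ by its Moreau envelope with parameter $\epsilon$. After rescaling the rows, this model satisfies (H) for some $\kappa$.

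Near each fixed point the cavities are proper. By dominated convergence, the moment equations converge there in $C^1$ as $\epsilon\to0$. By Lemma 5, both fixed points persist for small $\epsilon$. This contradicts uniqueness under (H). ∎

## 4. The linear-response defect

From now on assume (H). By Lemma 5, the fixed point is a smooth function of $(A,b)$. Put
$$
\delta=\|XA^{-1}X^\top\|\le\kappa,\qquad Y=X\Sigma^{1/2},\qquad S_{ij}=\sigma_i\sigma_jR_{ij}^2\,1_{\mathcal P}(i,j).
$$
Then
$$
\|Y\|^2=\|G\|\le\delta,\qquad\sum_iv_i|P_ir|^2\le\delta|r|^2,\qquad\|S\|_F^2=\Delta,\qquad\|S\|\le\delta.\tag{5}
$$
For the last bound, $S$ is entrywise between $0$ and the Schur product $G\circ R$, whose norm is at most $\|G\|$.

Write
$$
F_i=\begin{pmatrix}1&\gamma_i\\\gamma_i&\gamma_i^2+\omega_i\end{pmatrix},\qquad\alpha_i=\frac{\gamma_i}{v_i},\qquad\beta_i=\frac{\omega_i-1}{v_i}.
$$
By (F4), $F_i$, $F_i^{-1}$, $\omega_i$ and $\omega_i^{-1}$ are universally bounded. At probes, $\alpha_i=\beta_i=0$.

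**Lemma 6.** We have $|\alpha_i|+|\beta_i|\le C\vartheta$. Under the variation (2), $|\dot\alpha_i|+|\dot\beta_i|\le C\vartheta|P_ir|$.

*Proof.* By (3), $f_i'$ is the residual of $\varphi_i'$ after projection onto affine functions in $L^2(q_i)$. Its norm is thus at most $\sigma_i$. Taylor's formula also gives
$$
|f_i'|\le C\operatorname{Lip}(\varphi_i'')\,v_i(1+\xi_i^2).\tag{6}
$$
So $\|f_i'\|_{L^2(q_i)}\le C\vartheta\sigma_i$. Integration by parts under $q_i$ gives
$$\mathbb E\xi_i^{k+1}=k\mathbb E\xi_i^{k-1}-\sigma_i\mathbb E[f_i'\xi_i^k].$$
Hence the first six moments of $\xi_i$ are within $C\vartheta v_i$ of the Gaussian ones. This proves the first claim.

The derivatives $\dot\gamma_i$ and $\dot\omega_i$ are linear in $c_i=F_i^{-1}P_ir$, with coefficients that are fixed polynomials in those six moments. The coefficients vanish at the Gaussian moments, because quadratic tilts preserve Gaussianity. So $|\dot\gamma_i|+|\dot\omega_i|\le C\vartheta v_i|P_ir|$. Finally, $|\dot v_i|\le\sqrt2v_i|P_ir|$. ∎

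Let $D_p$ denote differentiation in the direction $(\dot A,\dot b)$ corresponding to $p$. When we differentiate $\Phi$, the site variations cancel by moment matching. Hence
$$
D_p\Phi=\mathbb E_q\big[\dot b^\top\theta-\tfrac12\theta^\top\dot A\theta\big].\tag{7}
$$
For the exact posterior, $\nabla_b^2\log Z=\Gamma$. We measure the failure of the corresponding EP identity by
$$
\Xi=\nabla_b^2\Phi-\Sigma,\qquad\Lambda=\Sigma^{-1/2}(\nabla_b^2\Phi)\Sigma^{-1/2}.
$$
Since $\Lambda$ is the linear block of $J^{-1}$, we have $\|\Lambda\|\le C$.

**Proposition 7.** For every $p$,
$$
\|\Lambda-I\|_F\le C\vartheta^2\delta\sqrt\Delta,\qquad|\operatorname{tr}(\Sigma^{-1}D_p\Xi)|\le C\vartheta^2\delta\sqrt\Delta\,|p|.
$$

*Proof.* **An inverse bound.** Given $y\in\mathbb R^N$, put
$$g=y-S\beta y,\qquad B=\sum_j\sigma_j\beta_jy_ju_ju_j^\top,\qquad B_i=u_i^\top Bu_i.$$
Then $\sigma_iB_i=\omega_iy_i-g_i$. Substitute this into $\|B\|_F^2=\sum_i\sigma_i\beta_iy_iB_i$, and use $(F_i^{-1})_{22}=1/\omega_i$. The result is
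$$
\langle(0,B),J(0,B)\rangle=\sum_i\frac{\beta_i}{\omega_i}\sigma_iB_ig_i\le C\|B\|_F|g|.
$$
Lemma 5 gives $\|B\|_F\le C|g|$, and then $|y|\le C|g|$.

Thus $K=(I-S\beta)^{-1}$ exists and $\|K\|\le C$. The matrix $T=KS=SK^\top$ satisfies $\|T\|_F\le C\sqrt\Delta$ and $K=I+T\beta$.

**A formula for $\Lambda$.** Solve (2) with $p=(\ell_0,0)$. Write $c_i=(c_i',c_i'')$ and $s_i=(s_i',s_i'')$. The equation $F_ic_i=P_ir$ gives
$$
s_i'=\gamma_ic_i'',\qquad s_i''=\gamma_iu_i^\top\ell+(\omega_i-1)c_i''.
$$
Since $B=\sum_js_j''u_ju_j^\top$, we also have $c_i''=\sum_{j\ne i}R_{ij}^2s_j''$. With $y_i=\sigma_ic_i''$, these equations become
$$
y=S(\alpha Y\ell+\beta y),\qquad\ell=\ell_0+Y^\top\alpha y.
$$
Therefore
$$
\Lambda=(I-Y^\top\alpha T\alpha Y)^{-1},\qquad(\sigma_ic_i'')_i=T\alpha Y\Lambda\ell_0,\qquad(s_i''/\sigma_i)_i=K^\top\alpha Y\Lambda\ell_0.\tag{8}
$$
The first claim follows from $\Lambda-I=\Lambda Y^\top\alpha T\alpha Y$.

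**Differentiation.** Let $|p|=1$ and $r=(\ell,B)=J^{-1}p$, so that $|r|\le C$. By (8), $\nabla_b^2\Phi=(\Sigma^{-1}-X^\top\alpha T\alpha X)^{-1}$. Also $\dot T=K\dot SK^\top+T\dot\beta T$. Put $\hat G=Y\Lambda^2Y^\top$ and $\Omega=K^\top\alpha\hat G\alpha K$. Then
$$
\operatorname{tr}(\Sigma^{-1}\dot\Xi)=\sqrt2\operatorname{tr}((\Lambda^2-I)B)+2\operatorname{tr}(\Lambda^2Y^\top\dot\alpha T\alpha Y)+\operatorname{tr}(\alpha\hat G\alpha T\dot\beta T)+\operatorname{tr}(\Omega\dot S).
$$
We bound each term by $C\vartheta^2\delta\sqrt\Delta$.

The first is bounded by the first claim. For the second, Lemma 6 and (5) give $\|\dot\alpha Y\|_F^2=\sum_iv_i\dot\alpha_i^2\le C\vartheta^2\delta$, while $\|T\alpha Y\|_F\le C\vartheta\sqrt{\delta\Delta}$.

For the third, $\sum_jS_{ij}^2\le\sum_jG_{ij}^2\le\delta v_i$. Hence $\|\dot\beta T\|_F\le C\|\dot\beta S\|_F\le C$. Combine this with $\|\alpha\hat G\alpha T\|_F\le C\vartheta^2\delta\sqrt\Delta$.

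For the fourth, on $\mathcal P$ we have $\dot S_{ij}=R_{ij}E_{ij}$, where
$$
E_{ij}=2\dot G_{ij}-G_{ij}\Big(\frac{\dot v_i}{2v_i}+\frac{\dot v_j}{2v_j}\Big).
$$
Since $\dot G=\sqrt2YBY^\top$, the same row bound and (5) give $\|E\|_F\le C\delta$. Both $\|K-I\|_F$ and $\|\hat G-G\|_F$ are at most $C\sqrt\Delta$, so $\|\Omega-\alpha G\alpha\|_F\le C\vartheta^2\sqrt\Delta$. Since $G_{ij}R_{ij}=S_{ij}$ on $\mathcal P$,
$$
|\operatorname{tr}(\Omega\dot S)|\le\|E\|_F\big(\|\alpha S\alpha\|_F+\|\Omega-\alpha G\alpha\|_F\big)\le C\vartheta^2\delta\sqrt\Delta.\qquad∎
$$

## 5. Proof of Theorem 2

Take $A=I$. We may assume that each $\varphi_i$ is smooth with bounded third derivative. Indeed, symmetric mollification preserves (H), does not increase $\vartheta$, and converges uniformly. The fixed points converge by Lemma 5 and uniqueness, so the conclusions pass to the limit.

### Step 1: localization

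Starting from $(I,b)$, solve
$$
dA_t=\Sigma_t^{-1}dt,\qquad db_t=\Sigma_t^{-1}m_t\,dt+\Sigma_t^{-1/2}dW_t.
$$
Here $W$ is a standard Brownian motion, and a subscript $t$ means evaluation at $(A_t,b_t)$. Since $A_t\preceq\Sigma_t^{-1}\preceq A_t+X^\top X$, integration gives
$$
e^tI\preceq A_t\preceq\Sigma_t^{-1}\preceq A_t+X^\top X\preceq(1+\kappa)e^tI,\qquad\delta_t\le\kappa e^{-t}.\tag{9}
$$
The coefficients are smooth and $\nabla_bm$ is bounded, so the solution exists for all time. All stochastic integrands below are bounded on finite intervals.

By (F1), $\Gamma_t$ lies between $(A_t+X^\top X)^{-1}$ and $A_t^{-1}$, as does $\Sigma_t$. Therefore
$$
\|(\Gamma_t-\Sigma_t)\Sigma_t^{-1}\|\le Ce^{-t}.\tag{10}
$$
The generator of the process is
$$
\mathcal Lg=D_Ag[\Sigma^{-1}]+m^\top\Sigma^{-1}\nabla_bg+\tfrac12\operatorname{tr}(\Sigma^{-1}\nabla_b^2g).
$$
Put $\varepsilon=\mu-m$. For a fixed function $g$ of $\theta$, direct differentiation gives
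$$
\mathcal L\,\mathbb E_\pi g=-\mathrm{Cov}_\pi(g,\theta^\top\Sigma^{-1}\varepsilon).\tag{11}
$$

For EP, (7) gives, for each fixed symmetric matrix $Q$,
$$
D_A\Phi[Q]+\tfrac12\operatorname{tr}(Q\nabla_b^2\Phi)+\tfrac12\nabla_b\Phi^\top Q\nabla_b\Phi=\tfrac12\operatorname{tr}(Q\Xi).\tag{12}
$$
Apply $D_p$, and only afterwards set $Q=\Sigma^{-1}$. For every fixed quadratic polynomial $p$, Proposition 7 yields
$$
|\mathcal L\,\mathbb E_qp|=\tfrac12|\operatorname{tr}(\Sigma^{-1}D_p\Xi)|\le C\vartheta^2\delta\sqrt\Delta\,|p|.\tag{13}
$$
Taking $p$ linear bounds $\Sigma^{-1/2}\mathcal Lm$. Taking $p=\zeta^\top B\zeta$, with $\zeta$ frozen, bounds $\Sigma^{-1/2}(\mathcal L\Sigma)\Sigma^{-1/2}+\Lambda^2$; the term $\Lambda^2$ comes from the quadratic variation of $m$. Using Proposition 7 again,
$$
|\Sigma^{-1/2}\mathcal Lm|+\|\Sigma^{-1/2}(\mathcal L\Sigma+\Sigma)\Sigma^{-1/2}\|_F\le C\vartheta^2\delta\sqrt\Delta.\tag{14}
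$$

### Step 2: propagation of $\Delta$

We claim that
$$
\mathbb E\Delta_t\le Ce^{-2t}\Delta_0.\tag{15}
$$
Put $\bar G=e^tG_t$ and
$$
\Delta_t^*=\sum_{\mathcal P}\frac{\bar G_{ij}^4}{|x_i|^2|x_j|^2}.
$$
By (9), $\Delta_t^*$ is comparable to $e^{2t}\Delta_t$, and $|\bar G_{ij}|\le|R_{ij}||x_i||x_j|$.

Apply Itô's formula to $\Delta_t^*$. By (14), the drift of $\bar G$ has Frobenius norm at most $Ce^{-2t}\sqrt{\Delta_t^*}$. By Cauchy–Schwarz, it contributes at most $Ce^{-2t}\Delta_t^*$.

The coordinate $W^a$ acts through the variation $p=(e_a,0)$. Its effect on $G$ is
$$
\dot G_{ij}^a=\sqrt2\,\sigma_i\sigma_j\sum_kR_{ik}R_{jk}s_k''.
$$
Use (8), the bound $\|K^\top\alpha Y\Lambda\|^2\le C\delta$, and the fact that $s_k=0$ at probes. For $(i,j)\in\mathcal P$,
$$
\sum_a(\dot G_{ij}^a)^2\le C\delta\,v_iv_j\sum_{k\text{ active}}v_kR_{ik}^2R_{jk}^2\le C\delta\,\sigma_i\sigma_j\big((S^2)_{ij}+2\delta S_{ij}\big).
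$$
The last term accounts for $k\in\{i,j\}$. The second-order Itô term is therefore at most
$$
6e^{2t}\sum_{\mathcal P}R_{ij}^2\sum_a(\dot G_{ij}^a)^2\le Ce^{2t}\delta_t\big(\operatorname{tr}S^3+2\delta_t\Delta_t\big)\le Ce^{-2t}\Delta_t^*,
$$
because $\operatorname{tr}S^3\le\|S\|\|S\|_F^2\le\delta_t\Delta_t$. Gronwall's inequality proves (15).

### Step 3: the errors vanish at infinity

In this step only, $O_*$ allows deterministic constants that depend on the whole model, but not on $t$ or the Brownian path.

We have $\pi_t\propto e^{-\sum_if_i}q_t$. By (6), $|f_i'|\le O_*(e^{-t})(1+\xi_i^2)$. The log-Sobolev inequalities for $\pi_t$ and $\mathcal N_i$, followed by Talagrand's inequality, give
$$
\mathrm{KL}(q_t\|\pi_t)+\sum_i\mathrm{KL}(q_{i,t}\|\mathcal N_{i,t})=O_*(e^{-3t}),\qquad\mathcal W_2(q_t,\pi_t)=O_*(e^{-2t}).
$$
Hence $|\varepsilon_t|=O_*(e^{-2t})$, $\|\Gamma_t-\Sigma_t\|_F=O_*(e^{-5t/2})$, and $\mathrm{TV}(\pi_{i,t},q_{i,t})\to0$ uniformly.

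Since $|f_i''|\le1$, we also have $|f_i(z_i)-f_i(m_i)|\le O_*(e^{-t})(1+|\zeta|^2)$. So, uniformly,
$$
\log Z_t-\Phi_t=\log\mathbb E_qe^{-\sum_if_i}-\sum_i\log\mathbb E_qe^{-f_i}\to0.
$$

We will use the following backward estimate. Suppose that an Itô process $M_t$ is bounded, tends to zero uniformly, and has drift of norm at most $Ce^{-t}|M_t|+a_t$. Then $M_t$ is minus the conditional expectation of its future integrated drift. Minkowski's and Gronwall's inequalities give
$$
\|M_t\|_{L^2}\le C\int_t^\infty\|a_s\|_{L^2}\,ds.\tag{16}
$$
The $O_*$ constants do not enter (16).

### Step 4: mean, covariance and evidence

By (11), the drift of $M_t=e^t\varepsilon_t$ is $(I-\Gamma\Sigma^{-1})M_t-e^t\mathcal Lm$. By (10) and (14), estimate (16) applies with $a_t=C\vartheta^2e^{-t/2}\sqrt{\Delta_t}$. Together with (15), this gives
$$
\|\Sigma_t^{-1/2}\varepsilon_t\|_{L^2}\le C\vartheta^2e^{-2t}\sqrt{\Delta_0}.\tag{17}
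$$

Next, (11) gives $\mathcal L\Gamma=-\Gamma\Sigma^{-1}\Gamma-\mathcal T$, where
$$
\mathcal T=\mathbb E_\pi\big[(\theta-\mu)(\theta-\mu)^\top\,(\theta-\mu)^\top\Sigma^{-1}\varepsilon\big].
$$
For symmetric $H$, the Poincaré inequality gives $\operatorname{Var}_\pi((\theta-\mu)^\top H(\theta-\mu))\le4e^{-2t}\|H\|_F^2$. By duality, $\|\mathcal T\|_F\le Ce^{-t}|\Sigma^{-1/2}\varepsilon|$.

With $D=\Gamma-\Sigma$,
$$
\mathcal LD=-2D-D\Sigma^{-1}D-\mathcal T-(\mathcal L\Sigma+\Sigma).
$$
So (16) applies to $M_t=e^{2t}D_t$ in Frobenius norm, with
$$a_t=Ce^t|\Sigma_t^{-1/2}\varepsilon_t|+C\vartheta^2\sqrt{\Delta_t}.$$
By (15) and (17), $\|a_t\|_{L^2}\le C\vartheta^2e^{-t}\sqrt{\Delta_0}$. At $t=0$, this and (17) prove (a).

The exact $\log Z$ satisfies (12) with zero right side. Hence
$$
\mathcal L(\log Z-\Phi)=-\tfrac12|\Sigma^{-1/2}\varepsilon|^2-\tfrac12\operatorname{tr}(\Lambda-I).
$$
Integrate over $[0,\infty)$ and take expectations. Use (15), (17), Proposition 7 and $|\operatorname{tr}(\Lambda-I)|\le\sqrt d\,\|\Lambda-I\|_F$. Since $\Delta_0\le\|G_0\|_F^2\le\kappa^2d$, this proves (c).

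### Step 5: marginals

Fix measurable functions $g_i$ of $z_i$ with $|g_i|\le1$.

**The exact drift.** We claim that for $f\in L^2(\pi_t)$,
$$
\sum_i|x_i|^2\,\mathrm{Cov}_{\pi_t}(g_i,f)^2\le C\operatorname{Var}_{\pi_t}f.\tag{18}
$$
Write $\pi_t=e^{-V}$. By (F2), it suffices to take $f=Lu$. Let $\partial_i$ be the derivative along $x_i/|x_i|$. The orthogonal directions integrate to zero, so
$$
\mathbb E[g_iLu]=\mathbb E[g_i(\partial_i^2u-\partial_iV\,\partial_iu)].
$$
Moreover, $\mathbb E(\partial_iV)^2=\mathbb E\partial_i^2V\le Ce^t$. The left side of (18) is thus at most $C\mathbb E\|\nabla^2u\|_F^2+Ce^t\mathbb E|\nabla u|^2$. By (F2), this is at most $C\mathbb E(Lu)^2$, which proves (18). By (11),
$$
\sum_i|x_i|^2(\mathcal L\,\mathbb E_\pi g_i)^2\le C|\Sigma^{-1/2}\varepsilon|^2.\tag{19}
$$

**The EP drift.** Freeze $\psi=\psi(\xi_i)$ at the current point. As $(A,b)$ varies, $q_i$ stays in an exponential family with sufficient statistic $\psi$.

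Let $c_i^a$ be the response in (2) to $p=(e_a,0)$, and put $\chi_i^2=\sum_a((c_i^a)'')^2$. The map $F_i^{-1}P_iJ^{-1}$ is bounded and has rank at most two, so $\sum_a|c_i^a|^2\le C$. By (8),
$$
\sum_iv_i\chi_i^2=\|T\alpha Y\Lambda\|_F^2\le C\vartheta^2\delta\Delta.
$$

The chain rule gives a vector $k\in\mathbb R^2$, independent of $g$, such that
$$
\mathcal L\,\mathbb E_{q_i}g=\mathrm{Cov}_{q_i}\Big(g,\ k\cdot\psi+\tfrac12\sum_a(c_i^a\cdot\psi)^2\Big).
$$
The function $\psi_1^2$ is affine in $\psi$. So the right side equals $\mathrm{Cov}_{q_i}(g,\tilde k\cdot\psi+\varrho)$ for some $\tilde k$, where $\|\varrho\|_{L^2(q_i)}\le C\chi_i$.

Taking $g=\psi$ and using moment matching gives $|\tilde k|\le C(|\mathcal L\,\mathbb E_q\psi|+\chi_i)$. By (13), $\mathcal L\,\mathbb E_q\psi(\xi_i)=P_ir^\circ$ for a single $r^\circ$ with $|r^\circ|\le C\vartheta^2\delta\sqrt\Delta$. Thus
$$|\mathcal L\,\mathbb E_{q_i}g_i|\le C(|P_ir^\circ|+\chi_i).$$
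Using (5), (9) and $|x_i|^2\le Ce^tv_i$, we obtain
$$
\sum_i|x_i|^2(\mathcal L\,\mathbb E_{q_i}g_i)^2\le C\vartheta^2\Delta_t.\tag{20}
$$

**Conclusion.** Apply (16) to the vector with entries $|x_i|(\mathbb E_{\pi_t}g_i-\mathbb E_{q_{i,t}}g_i)$. By (15), (17), (19) and (20), its initial norm is at most $C\vartheta\sqrt{\Delta_0}$. Choose each $g_i$ to attain the total variation distance at time zero. Since $v_i\le|x_i|^2$, this proves (b).

For (d), add $w/|w|$ as a probe. This increases $\kappa$ by at most 1 and $\Delta$ by at most $C$. The probe has variance at least $(1+\kappa)^{-1}$, so (d) follows from (b). ∎

## 6. Random designs and sharpness

### Proof of Theorem 3(a)

On $\mathcal E$, condition (H) holds, and all $v_i$ and $|x_i|^2$ are mutually comparable. Fix $j\le n$. Multiply the entire contribution $\tilde\varphi_j(z)=\varphi_j(z)+\lambda_0z^2/2$ of observation $j$ by $t\in[0,1]$. The solution $(m^0,\Sigma^0)$ at $t=0$ does not depend on $(x_j,\varphi_j)$.

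Differentiating in $t$ as in (2) gives
$$Jr=-P_j^*F_j^{-1}\mathrm{Cov}_{q_j}(\psi,\tilde\varphi_j).$$
So $|r|\le C\sigma_j(1+|\varphi_j'(0)|+|m_j|)$. Since $|\dot m_j|\le C|r|$, Gronwall's inequality gives, along the whole path,
$$
|r|\le C\sigma_jL_j,\qquad L_j:=1+|\varphi_j'(0)|+|x_j^\top m^0|.
$$
For $k\ne j$, (2) and Lemma 6 give $|\dot\tau_k|=\sqrt2|s_k''|/v_k\le C|P_kr|$. Put $D_k=\tau_k-\tau_k^0\in[-1,1]$. By (5),
$$
\sum_{k\ne j}D_k^4\le\sum_{k\ne j}D_k^2\le CL_j^2.
$$
With $G^0=X\Sigma^0X^\top$, the resolvent identity reads
$$
\big(1+(\tau_j+\lambda_0)G_{jj}^0\big)G_{ij}=G_{ij}^0-\sum_{k\ne j}G_{ik}D_kG_{kj}^0.
$$
Take $\ell^4$ norms over $i\ne j$. Bound the last term by its $\ell^2$ norm, and apply $\|G\|\le\kappa$ and Hölder's inequality. This yields
$$
\sum_{i\ne j}\frac{G_{ij}^4}{v_iv_j}\le CL_j^2\sum_{i\ne j}\Big(\frac{x_j^\top\Sigma^0x_i}{|x_i|}\Big)^4.\tag{21}
$$

Enlarge $\mathcal E$ to the event $\mathcal E_j$ that $A-\lambda_0x_jx_j^\top\succeq I$ and that $X$ without row $j$ has squared norm at most $\kappa$. This event is independent of $(x_j,\varphi_j)$.

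By (1) and (3), any fixed point with $b=0$ satisfies $Am=-\sum_kx_k\mathbb E_{q_k}\varphi_k'$. Take the inner product with $m$, and use
$$|\mathbb E_{q_k}\varphi_k'-\varphi_k'(m_k)|\le\sigma_k,\qquad m_k\varphi_k'(m_k)\ge m_k\varphi_k'(0).$$
On $\mathcal E_j$ this gives $|m^0|^2\le C\sum_{k\le n,\,k\ne j}(1+\varphi_k'(0)^2)$. Hence $\mathbb E[L_j^61_{\mathcal E_j}]\le C$.

Also $\|\Sigma^0\|\le1$ on $\mathcal E_j$. By Hölder's inequality with exponents $3$ and $3/2$, each term on the right of (21) has expectation at most $Cn^{-2}$ on that event. Every pair in $\mathcal P$ contains some $j\le n$, and $N\le\kappa n$. Summing proves the claim. ∎

### Proof of Theorem 3(b)

We may assume that the diagonal block has norm at most $\sqrt\kappa$. Replace $X_1$ by its Frobenius projection onto $\{\|X_1\|\le\sqrt\kappa\}$. This map is 1-Lipschitz, commutes with sign changes, and changes nothing when $\|X\|^2\le\kappa$.

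For $\tau\in[0,1]^N$, let $G(\tau)=X(I+X^\top\tau X)^{-1}X^\top$, and let $G^\circ(\tau)$ be its off-diagonal part. Sign invariance gives $\mathbb EG^\circ(\tau)=0$. The matrix $G(\tau)$ has bounded operator norm and is $C$-Lipschitz in $X_1$ in Frobenius norm. Therefore
$$
G(\tau)-G(\tau')=-G(\tau)(\tau-\tau')G(\tau')
$$
is $C\|\tau-\tau'\|_\infty$-Lipschitz in $X_1$.

By concentration, each off-diagonal entry of this difference has fourth moment at most $C\|\tau-\tau'\|_\infty^4n^{-2}$. Apply concentration again to the entrywise $\ell^4$ norm:
$$
\mathbb P\big(\|G^\circ(\tau)-G^\circ(\tau')\|_4>C\|\tau-\tau'\|_\infty(1+t)\big)\le2e^{-nt^2}.
$$
The same bound, without the factor $\|\tau-\tau'\|_\infty$, holds for $G^\circ(0)$.

The dyadic grid of mesh $2^{-k}$ in $[0,1]^N$ has at most $e^{C(k+1)n}$ points. Link each point to its rounding in the preceding grid, or to $0$ when $k=0$. Take $t=C'\sqrt{k+1}$ with $C'$ large, and use a union bound. With probability at least $1-e^{-n}$,
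$$
\sup_\tau\|G^\circ(\tau)\|_4\le C\sum_{k\ge0}2^{-k}\sqrt{k+1}\le C.
$$
Every fixed point has $\tau\in[0,1]^N$, and the stated conditions give $v_i\ge c$. So $\Delta\le C$. ∎

### Sharpness of Theorem 2(a)

Choose a density $e^{-V}$ with mean 0, variance 1, third moment $\mu_3\ne0$, and $\frac34\le V''\le\frac54$. Take $d=N=2$, $x_i=e_i$, $b=0$, and
$$
\varphi_i(z)=V(z)-\tfrac38z^2,\qquad A=\begin{pmatrix}1&r\\r&1\end{pmatrix}^{-1}-\tfrac14I.
$$
For small $r$, (H) holds with $\kappa=2$. The fixed point is $\tau_i=\frac14$, $\nu_i=0$, with $q_i=e^{-V}$, $\Sigma_{12}=r$ and $\Delta=2r^4$. Mehler's expansion gives
$$
\Gamma_{12}=r+\tfrac12\mu_3^2r^2+O(r^3).
$$
The squared covariance error is therefore at least a fixed multiple of $\Delta$ as $r\to0$. Both quantities add over independent copies of the model. So the order $\Delta$ is attained in arbitrarily high dimension, and the fourth power cannot be replaced by a higher one.
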